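# The Lorentzian Lichnerowicz conjecture for real-analytic manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a closed real-analytic Lorentzian manifold of dimension at least three with essential conformal group is conformally flat. There is no assumption on the topology of the manifold or on the structure of the group, which may be discrete.

## 1. Introduction

A group of conformal transformations is *essential* if it preserves no smooth metric in the conformal class. The Lorentzian Lichnerowicz conjecture, which goes back to D'Ambra and Gromov [DG], says that a closed Lorentzian manifold of dimension $n\ge3$ with essential conformal group is conformally flat. Its analogue in higher signature is false [Fr].

The best previous results are the following.

- For analytic metrics, the conjecture holds if $M$ is simply connected (Melnick–Pecastaing [MP]). It also holds if $n=3$ and the identity component of the group is essential (Frances–Melnick [FM2]).
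- On a closed analytic manifold that is not conformally flat, every conformal vector field is *locally* inessential (Dumitrescu–Frances–Melnick–Pecastaing–Zeghib [DFMPZ]). The global statement for one vector field is their Conjecture 2.
- The conjecture holds for essential actions of connected semisimple groups (Pecastaing [Pe]) and for compact quotients of conformally homogeneous spaces (Mehidi [Meh]). Incomplete locally homogeneous structures are left as a problem in [Meh]. Their local models are determined in [LMZ].

**Theorem.** *Let $(M,g)$ be a closed connected real-analytic Lorentzian manifold of dimension $n\ge3$ that is not conformally flat. Then $\mathrm{Conf}(M,g)$ preserves a smooth metric conformal to $g$.*

This settles the conjecture, and Conjecture 2 of [DFMPZ], for analytic metrics in all dimensions. It includes all closed locally conformally homogeneous manifolds, since these are analytic. We do not treat general smooth metrics.

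**Method.** Alekseevsky and Galaev [AG] classify essential homogeneous spaces by comparing the eigenvalues of one isotropy element on the tangent space, the Lie algebra and the curvature. We use this idea without homogeneity, in two ways. Applied to isotropy produced by recurrence, it gives either an invariant metric or an invariant null foliation (§§4–5). Applied to holonomy along the leaves, it handles the foliated case (§§6–8). We also borrow ideas from Zeghib's null foliations [Ze], Hervik's use of invariant theory for curvature [He], and the work of Fried and Carrière on incomplete affine structures [Fri, Ca].

## 2. Tools

Throughout, $M$ is as in the Theorem, $m=n-2$ and $G=\mathrm{Conf}(M,g)$. A compact group is inessential, so **we assume that $G$ is noncompact**. By averaging, we may pass to subgroups of finite index and to canonical double covers. We take $M$ time-oriented, with $G$ preserving the time orientation.

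Let $\mathcal L=|\Lambda^nTM|^{1/n}$, so that the conformal class is an $\mathcal L^2$-valued metric. Sections of $\mathcal L^w$ are *densities of weight $w$*. A positive section of $\mathcal L$ is a *scale*, that is, a metric in the class.

Let $\mathfrak k$ be the Lie algebra of conformal fields on the universal cover $\tilde M$, and $\mathfrak h_x$ the subalgebra vanishing at $x$. *Natural* means invariant under $G$ and $\mathfrak k$. *Generic* means outside a proper analytic subset.

In a null frame $(N,e_1,\dots,e_m,q)$ with $g(N,q)=1$, the *boost weight* of a tensor component is the number of arguments $q$ minus the number of arguments $N$. A *boost* is an element $N\wedge q$, and a *null rotation about $N$* is an element $N\wedge e\neq0$.

We use these known facts.

**(F1)** $G$ acts properly on the Cartan bundle $\hat M$ [Ko]. A point of $\hat M$ is a conformal frame together with the value of a Weyl connection at its base point. We write $\mathcal P$ for the structure group.

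**(F2)** Local conformal fields on $\tilde M$ extend to elements of $\mathfrak k$ [Am].

**(F3)** There is a $G$-invariant, $\mathcal P$-equivariant map $\Phi$ from $\hat M$ to an algebraic $\mathcal P$-module such that the stabilizer $I_x$ of $\Phi(\hat x)$ is the group of conformal germs fixing $x$. This is Gromov's Frobenius theorem; see [Mel] and [FM2, §3].

**(F4)** Every element of $\mathfrak h_x$ is linearizable [FM1]. Hence $\mathfrak h_x$ embeds in $\mathfrak{co}(T_xM)$. In particular, a nonzero $Y\in\mathfrak h_x$ vanishes on no hypersurface, and $g(Y,Y)$ has nonzero Hessian at $x$.

**(F5)** If all invariant polynomials without constant term vanish on a Lorentzian tensor, then it has only positive boost weights in some null frame [Bi]. We call such a tensor *nilpotent*.

**(F6)** A noncompact algebraic subalgebra of $\mathfrak{so}(1,n-1)$ either has a nonzero unipotent radical, consisting of null rotations about one line, or equals $\mathfrak{so}(T_1)\oplus\mathfrak c$. Here $T_1$ is Lorentzian, $\dim T_1\ge2$ and $\mathfrak c\subset\mathfrak{so}(T_1^\perp)$ (see [DO]). The unipotent radical is the kernel of the trace form.

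The next argument is taken from [FM2, §3].

**Lemma 1.** *Suppose $G$ preserves a finite measure on a subset of $M$, and a continuous reduction of $\hat M$ over it to an algebraic subgroup $\mathcal P_1$. Then $I_x\cap\mathcal P_1$ is noncompact for almost every $x$.*

*Proof.* Poincaré recurrence gives $f_i\to\infty$ with $f_ix\to x$. Choose $p_i\in\mathcal P_1$ with $f_i\hat xp_i^{-1}\to\hat x$. Then $p_i\to\infty$ by (F1), and $p_i\Phi(\hat x)\to\Phi(\hat x)$. Algebraic orbits are locally closed, so the stabilizer is noncompact. ∎

Call a density of weight $-1$ *admissible* if it is $G$-invariant, continuous, nonnegative, and smooth where positive.

**Lemma 2.** *If the admissible densities have no common zero, then $G$ is inessential.*

*Proof.* Take finitely many $\rho_i$ without common zero. Let $\chi$ be smooth and unbounded, zero on $[0,1]$, with $\chi'>0$ on $(1,\infty)$. The equation $\sum\chi(r\rho_i)=1$ defines a smooth invariant scale $r$. ∎

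## 3. Null line fields

A Weyl connection has the form $\nabla_X=\nabla^g_X+\Upsilon\cdot X$, where
$$(\Upsilon\cdot X)Y=\Upsilon(X)Y+\Upsilon(Y)X-g(X,Y)\Upsilon^\sharp .$$
With $W$ the Weyl tensor and $\mathsf P^g$ the Schouten tensor, its curvature is
$$R(X,Y)=W(X,Y)+\mathsf P_Y\cdot X-\mathsf P_X\cdot Y,\qquad \mathsf P=\mathsf P^g-\nabla^g\Upsilon+\Upsilon\otimes\Upsilon-\tfrac12|\Upsilon|^2g. \tag{1}$$
The skew part of $\mathsf P$ gives the curvature of $\mathcal L$.

Let $N$ be a null line field; we also write $N$ for a local section. Put
$$F=N^\perp,\qquad E=F/N,\qquad Q=TM/F\cong\mathcal L^2\otimes N^{-1}.$$
Call $N$ *umbilic* if $\nabla^g_XN\equiv\epsilon X \pmod N$ for all $X\in F$, for some function $\epsilon$.

In that case Weyl connections preserving $N$ exist, and any two differ by a form $\Upsilon$ annihilating $F$. Thus $F$ is integrable. The induced connection on $N$ is independent of the choice, and so are the connections along the leaves on $\mathcal L$, $E$ and $Q$. The last of these is the Bott connection. We write $\Omega$ for the curvature of $N$.

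Call an umbilic $N$ *good* if $W$ has no negative boost weights and $\mathsf P(F,N)=0$. A *Walker metric* is a local metric in the class for which the line $N$ is parallel.

**Lemma 3.** *For $m\ge2$, the condition on $W$ implies $\mathsf P(F,N)=0$. If $N$ is good, then $R(N,F)$ acts trivially on $N$, $E$ and $\mathcal L$. If moreover $W(q,N,e,e')=0$ for all $e,e'$, then Walker metrics exist locally.*

*Proof.* Insert (1) into $g(R(X,Y)N,e')=0$.

- The pairs $(e,N)$ and $(q,N)$ give $\mathsf P(N,F)=0$.
- The pairs $(e_i,e_j)$ give $\mathsf P(F,N)=0$ if $m\ge2$.
- The pairs $(q,e)$ give $\mathsf P(e,e')-\mathsf P(e',e)=\pm W(q,N,e,e')$.

The second assertion now follows from (1). Under the last hypothesis $\mathcal L$ is flat along the leaves, and a scale parallel along the leaves is a Walker metric. ∎

**Lemma 4.** *Let $N$ be a meromorphic null line field on $\tilde M$, good at generic points and normalized by an auxiliary Riemannian metric. It extends analytically to $\tilde M$ if either:*

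*(a) $\epsilon$ is bounded near every point of $\tilde M$; or*

*(b) each generic point is a zero of some $Y\in\mathfrak k$ whose linear part has the form $N\wedge Z\ne0$, and which is Killing for a local metric in the class having $\epsilon=0$.*

*Proof.* In case (b), write $L_Yg=2\psi g$. Changing from the local metric to $g$ gives $d\psi\wedge N^\flat=\pm\epsilon\,(N\wedge Z)^\flat$ at the zero. If $\epsilon$ were unbounded near $x$, a limit of normalized fields $Y$ would be a nonzero element of $\mathfrak h_x$ with zero linear part. So (F4) gives (a).

Assume (a). On the manifold of triples $(y,N,\epsilon)$, modulo common scaling of $N$ and $\epsilon$, the transport equations
$$\nabla^g_XN=\epsilon X,\qquad X\epsilon=-\mathsf P^g(X,N)\qquad(X\in N^\perp) \tag{2}$$
define an analytic distribution of rank $n-1$. The second equation says $\mathsf P(X,N)=0$, so the graph of our field is tangent to this distribution.

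Through any $x$ choose an analytic timelike curve whose other points are generic. Along it $(N,\epsilon)$ extends analytically to $x$, by boundedness. Move the lifted curve by the flows of a local frame of the distribution. The result is an analytic graph over a neighbourhood of $x$. It agrees with our field on an open set, hence everywhere. ∎

Now let $N$ be analytic and good. A *basic tensor of type $(a,b)$* is an analytic section of
$$Q^{-a}\otimes\mathcal L^{-b}\otimes(E\otimes\mathcal L^{-1})^{\otimes j}$$
that is parallel along $N$. Note that $E\otimes\mathcal L^{-1}$ is Euclidean. For a basic $S$, we write $\nabla S$ for the derivative along the leaves. By Lemma 3 it is basic of type $(a,b+1)$. Call $S$ *parallel* if $\nabla S=0$, and *polynomial* if some $\nabla^jS$ vanishes.

Near a leaf $L=\{u=0\}$, with $u$ a local first integral, write $S=u^kS'$ with $S'|_L\not\equiv0$. The *leading coefficient* $S^L=(du)^k\otimes S'|_L$ is well defined and has type $(a+k,b)$. We will often use that a proper analytic union of leaves in a closed manifold is a finite union of compact leaves.

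**Lemma 5.** *Let $N$ be a natural good field on $M$, and $S\not\equiv0$ a natural basic tensor.*

*(i) There is an admissible density whose zero set is an analytic union of leaves $L$ on which $S^L$ is polynomial. It vanishes identically only if $S$ is polynomial.*

*(ii) If $S$ has type $(0,b)$ with $b>0$, there is an admissible density vanishing exactly on the leaves where $S\equiv0$.*

*Proof.* Put $s_j=|\nabla^jS'|^2$. These are defined up to a common positive factor. By Noetherianity and compactness there are $J<J'$ with two properties: $s_0,\dots,s_J$ have no common zero, and the vanishing of $s_{J+1},\dots,s_{J'}$ at a point forces that of all later $s_j$.

Off the common zero set of $s_{J+1},\dots,s_{J'}$, the equation
$$\sum_{j\le J}s_jr^{2j}=\sum_{J<j\le J'}s_jr^{2j}$$
has a unique positive solution $r$, which is an analytic invariant scale. Near that zero set $r\to\infty$. So $1/r$ proves (i).

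For (ii), take a root of $\sum_{j\le J}|\nabla^jS|^{2d/(b+j)}$, with $d$ sufficiently divisible. ∎

## 4. Reductive isotropy

Let $\mathcal W$ be the Weyl tensor if $n\ge4$, and the Cotton–York tensor (defined up to sign) if $n=3$. At generic points $\mathfrak h_y$ acts trivially on the normal space of the $\mathfrak k$-orbit. If generically $\mathfrak h_y\subset\mathfrak{so}(T_yM)$, then $\mathfrak k$ preserves a metric in the class near each generic point.

**Proposition 6.** *If $\mathfrak h_y=\mathfrak{so}(T_1)\oplus\mathfrak c$ as in (F6) for almost every $y$, then $G$ is inessential.*

*Proof.* A nonzero boost-invariant tensor is not nilpotent. So the polynomial invariants of $\mathcal W$ give a natural analytic density $\rho\not\equiv0$ of weight $-w<0$.

**The ideal attached to a generic point.** Work near a generic $y$ in a $\mathfrak k$-invariant metric. Put $\dim T_1=k+1$ and take a boost $B\in\mathfrak h_y$. Then $\mathrm{ad}\,B$ is diagonalizable on $\mathfrak k$, with eigenvalues $0,\pm1$.

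If $k\ge2$, invariance under $\mathfrak{so}(T_1)$ shows that $T_1^\perp$ is totally geodesic, and that $T_1$ is integrable and umbilic with parallel mean curvature. So the metric is a warped product, and is conformal to a direct product. Its Lorentzian factor has full isotropy, hence constant curvature, and the algebras $\mathfrak{so}(T_1)$ generate its Killing algebra. Let $\mathfrak i$ be this Killing algebra if the curvature is nonzero, and its translation part otherwise.

If $k=1$, the $\pm1$ eigenspaces are lines $\mathbb RX_\pm$. Let $\mathfrak i$ be the span of $X_+$, $X_-$ and $[X_+,X_-]$. It is abelian, Heisenberg or $\mathfrak{sl}_2$.

In all cases $\mathfrak i$ is an ideal of $\mathfrak k$.

**Nilpotent ideals.** Take nonzero $X_\pm\in\mathfrak i$ with $[B,X_\pm]=\pm X_\pm$. Near $y$ the ideal $\mathfrak i$ acts freely. The field $B$ induces on its orbit space a Killing field with zero 1-jet, hence zero. So at each nearby point a unique element of $B+\mathfrak i$ vanishes, and it is a boost. By analyticity this holds at all generic points of $\tilde M$.

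The null eigenlines $N_\pm$ of these boosts are meromorphic. In a local invariant metric, boost invariance makes $N_\pm$ parallel along $N_\pm^\perp$ and good. By Lemma 4(b), both extend analytically. Also $\rho$ is basic for both.

Apply Lemma 5 to $\rho$ and each of $N_\pm$. For $k=1$ the lines are natural on a double cover. For $k\geq 2$ the norms $|\nabla^j\rho|$ are computed in the Riemannian factor of the product, so they are natural; we choose $J,J'$ on a compact fundamental domain. In both cases we obtain admissible densities.

Suppose these densities have a common zero. Then $\rho$ vanishes on the two leaves through it, with polynomial leading coefficients. Since $\rho\not\equiv0$ is parallel along $N_-$, that line is tangent to the leaf of $N_+^\perp$. So the two leaves coincide. Call this leaf $L$. The algebra $\mathfrak k$ is tangent to it, since $\rho$ is natural.

Along $L$, the operator $L_B-\nabla^\pm_B$ acts on $Q$ and $\mathcal L$ by scalars $\mu_\pm$ and $\lambda_\pm$. Let $j>0$ be the order of $\rho$ along $L$, and $d_\pm$ the degrees of $\rho^L$. The norm of the top derivative of $\rho^L$ is both parallel and $B$-invariant, so
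$$j\mu_\pm+(w+d_\pm)\lambda_\pm=0 .$$
The two Weyl connections differ along $L$ by a form $\Upsilon$ with $\Upsilon(N)=0$. They therefore agree on $Q\otimes\mathcal L^{-1}$ along $L$, which gives $\mu_+-\lambda_+=\mu_--\lambda_-$. Thus $\mu_+$ and $\mu_-$ have the same sign.

On the other hand, $X_\mp$ induces a nonzero field on the local leaf space of $N_\pm^\perp$, with a zero of some order $i_\pm+1\ge1$ at $L$. The relation $[B,X_\mp]=\mp X_\mp$ gives $i_\pm\mu_\pm=\pm1$. So the signs are opposite, a contradiction. Lemma 2 now applies.

**Semisimple ideals.** We may now assume that every attached ideal is $\mathfrak i=\mathfrak{so}(V)$, with $V=\mathbb R^{1,k+1}$, or $V=\mathbb R^{2,k}$ and $k\ge2$. By isotropy invariance, the form $\gamma(A,A)=g(A,A)$ on $\mathfrak i$ is
$$\gamma(A,A)=\alpha\langle A,A\rangle\pm\langle Ap,Ap\rangle .$$
Here $\langle A,A\rangle$ is the Killing form, $p\in V$ depends on the point, and $\alpha=0$ if $k\ge2$.

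The objects $\alpha$, $\Pi=\pm p\otimes p$ and $\phi=\operatorname{tr}\Pi$ have weight 2 and extend analytically to $\tilde M$. For $k=1$ this holds because $\phi^2$ and $\phi^3$ are polynomials in $\gamma$. By analyticity, generic isotropy acts on $\mathfrak i$ as $\Lambda^2p^\perp$ if $\Pi\not\equiv0$. For $k\ge2$, the fields in $\Lambda^2p(x)^\perp$ vanish at $x$ whenever $p(x)\neq 0$.

If $\alpha$ and $\phi$ have no common zero, then $\operatorname{tr}\gamma^2>0$. Its sum over the finitely many images of $\mathfrak i$ under lifts of $G$ defines an invariant scale. So assume that every attached ideal has a common zero $x$ of $\alpha$ and $\phi$.

The function $\rho^4(\alpha^2+\phi^2)^w$ is $\mathfrak k$-invariant, not identically zero, and vanishes at $x$. Its leading Taylor term is an invariant polynomial on $T_xM/\mathfrak i(x)$. Hence:

(E) *No element of $\mathfrak h_x$ has only eigenvalues of negative real part on $T_xM/\mathfrak i(x)$.*

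If $V=\mathbb R^{2,k}$, then $\mathfrak h_x$ contains a bivector spanning a totally null plane. Indeed, either $p(x)$ is nonzero and null, or $\gamma_x=0$ and $\mathfrak i\cap\mathfrak h_x$ has codimension at most one. That bivector is an everywhere null field, contradicting (F4). So $V=\mathbb R^{1,k+1}$. Below, $(A,D,A^-)$ denotes an $\mathfrak{sl}_2$-triple with $[D,A]=2A$.

*Suppose $p(x)=0$.* Then $\mathfrak i(x)$ is totally null. If it is a line, then $k=1$ and the isotropy in $\mathfrak i$ is spanned by some $A,D$. Since $D$ has eigenvalue $-2$ on that line and $2$ on the null rotation $A$, its eigenvalues on $T_xM$ have real parts $-2,-4,-6$. This contradicts (E). So $\mathfrak i$ fixes $x$, and by (F6) it acts on $T_xM$ as $V$ plus a trivial module. The quadratic term of $\Pi$ then shows that $p$ changes causal type near $x$, at points where $p\ne0$. Such fixed points have codimension at least three.

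*Suppose $p_0=p(x)\ne0$.* Take $A=p_0\wedge e$ with $e\perp p_0$ a unit vector. If $A(x)\ne0$, then $k=1$ and we may choose $D$ vanishing at $x$. It has eigenvalue $2$ on the null vector $A(x)$ and $-2$ on the spacelike vector $A^-(x)$. The remaining real parts are $-2$ or $-6$, contradicting (E). So $A(x)=0$. Since $g(A,A)=\pm\langle p,p_0\rangle^2$, (F4) gives $d\phi_x\neq0$. The linear part of $A$ has no dilation, because it fixes $\Pi(x)$, and its square has rank one. So it is a null rotation about the line of $(d\phi_x)^\sharp$.

In either case there is a hypersurface $\Sigma$ across which $p\ne0$ passes from spacelike to timelike. On the timelike side the boosts centralize $\mathfrak i$. So $\gamma\geq0$ there, and the ideal $\hat{\mathfrak i}$ attached there commutes with $\mathfrak i$.

The vectors $p$ and $\hat p$ cannot both be spacelike at a generic point, since the simple ideal attached to that point would then meet both $\mathfrak i$ and $\hat{\mathfrak i}$. So $\hat p$ changes type across $\Sigma$ in the opposite direction. On $\Sigma$ we have $\phi=\hat\phi=0$ and $\gamma,\hat\gamma\ge0$, which forces $\alpha=\hat\alpha=0$.

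At a generic $x\in\Sigma$, the second case therefore applies to both ideals. It gives commuting null rotations $A,\hat A$, necessarily about one line $N$. The vectors $D(x)$ and $\hat D(x)$ are null and are killed by $A$ and $\hat A$ respectively, so they lie in $N$. Hence a nontrivial combination of $D$ and $\hat D$ vanishes at $x$.

This combination rescales $A$ or $\hat A$ nontrivially, and it kills $N$ because it preserves $d\phi_x$. So its dilation is nonzero. But for a suitable $j\ge0$ it preserves the density $\rho\phi^{-j}$, which is nonzero at $x$ and has weight $-w-2j\neq0$. This is a contradiction. ∎

## 5. The invariant foliation

**Proposition 7.** *If Proposition 6 does not apply, then $M$ carries a natural analytic null line field $N$ admitting local Walker metrics, with $\Omega(q,N)=0$.*

*Proof.* By (F6) there are two cases.

**Case 1: on a set of positive measure, $I_x$ is compact or $\mathfrak h_x\not\subset\mathfrak{so}(T_xM)$.** Then:

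(V) *A natural density $\rho$ of weight $-w<0$ vanishes if some power of it is meromorphic and $|\rho|^{n/w}$ is integrable.*

Indeed, $\rho$ vanishes where the isotropy contains a dilation. By Lemma 1 for the measure $|\rho|^{n/w}$, it vanishes almost everywhere that $I_x$ is compact. Analyticity then gives $\rho\equiv 0$.

In particular $\mathcal W$ is nilpotent everywhere. Let $\mathcal W'=\mathcal W\circ\mathcal W$ if this is not identically zero, and $\mathcal W'=\mathcal W$ otherwise. Then $\mathcal W'$ has pure boost weight 2.

This is immediate for $n=3$. For $n\ge4$, the weight 1 part of $W$ is a map $J$ from $E$ to the Lorentzian space $\Lambda^2E\oplus\mathbb R\,q\wedge N$, and $W\circ W=J^*J$. If this vanishes, then $J=e^\flat\otimes(\eta+t\,q\wedge N)$ with null image. Tracelessness of $W$ gives $te=\pm\iota_e\eta$, so $J=0$.

Put $\Theta_{abcd}=\mathcal W'_{aecf}\mathcal W'_b{}^e{}_d{}^f$, or $\Theta=\mathcal W'\otimes\mathcal W'$ if $n=3$. This is a nonzero natural analytic tensor of the form $\theta^{\otimes4}$, where $\theta$ is a null covector of weight $-w\le0$. It defines $N$ on $U=\{\Theta\ne0\}$.

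*$N$ is good.* Evaluate $\Theta$ on the parallel transport of $N(x)$ along a geodesic from $x$, and differentiate eight times. In auxiliary Riemannian norms this gives
$$|\theta|\,|\nabla^gN|^2\le C.$$
So the form $(X,Y)\mapsto(\nabla^g_X\theta)(Y)$ on $F$ is bounded. The norm of its value on $X=\theta^\sharp$ is a natural density of weight $-3-2w$, and vanishes by (V). The form then descends to $E$. The norm of its trace-free part has weight $-2-w$, and also vanishes. So $N$ is umbilic, and good if $n\ge4$.

For $n=3$, the density $|\mathsf P(e,\theta^\sharp)|$ has weight $-3-w$ and is $O(1+|\theta||\nabla^g\nabla^gN|)$. Both $|\theta|^{1/2}$ and $|\theta|^{1/2}\nabla^gN$ are bounded and subanalytic. Such functions have integrable derivatives, since they have boundedly many monotonicity intervals on coordinate lines. So this density is integrable, and (V) shows that $N$ is good.

By Lemma 3, Walker metrics exist on $U$. In suitable coordinates [Wa] they are
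$$2\,du\,dv+h_{ij}(u,x)dx^idx^j+2A_i(u,x)dx^idu+H(u,x,v)du^2,\qquad N=\mathbb R\partial_v. \tag{3}$$
Here $\partial_v^3H=0$. For $n\ge4$, the equation $W(q,N,q,N)=0$ makes $\partial_v^2H$ a multiple of the scalar curvature of $h$. For $n=3$, $\partial_v^3H$ is a Cotton component of negative weight. So the components of $\Theta$ are polynomial in $v$.

*$N$ extends.* Along a $g$-geodesic $c$ tangent to $N$, (2) gives $\epsilon=s'/s$ with $s''=-\mathsf P^g(c',c')s$. If $\epsilon$ were unbounded on $U$, some such $s$ would have a first zero $t_0$.

Along $c$ the Walker metric is $s^{-2}g$, and $v=\int s^{-2}dt$. Write $\Theta=f\,(c'^\flat)^{\otimes4}$ in the scale $g$. Then $s^{4w}f$ is a nonzero polynomial in $v$, and by analyticity this holds up to $t_0$. Since $|v|\to\infty$ there, $f(t_0)\ne0$. So $c(t_0)\in U$, where $\epsilon$ is finite, a contradiction.

By Lemma 4(a), $N$ extends. By continuity and Lemma 3, Walker metrics exist everywhere. Finally $\Omega(q,N)$ is an analytic natural density of weight $-2$, so it vanishes by (V).

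**Case 2: generically $\mathfrak h_x\subset\mathfrak{so}(T_xM)$ has a nonzero unipotent radical.** This radical defines a natural meromorphic $N$. Work in a local invariant metric, and take $Y\in\mathfrak h_x$ with linear part $A=N\wedge e$.

Along the zero set of $Y$, the tensor $\nabla Y$ is parallel and remains a null rotation about $N$. So the derivative of the line $N$ vanishes on $\ker A$. This derivative is $A$-invariant and takes values in $\mathrm{Hom}(N,E)$, on which $A$ acts trivially. So it also vanishes on $\operatorname{im}A$, and hence on $F$.

Tensors killed by $A$ have no negative boost weights, so $N$ is good. The weight 0 part of $W$ is invariant under $\mathfrak{so}(\langle N,e,q\rangle)$. With the first Bianchi identity this gives $W(q,N,e',e'')=0$. Similarly $A\cdot\Omega=0$ gives $\Omega(q,N)=0$. Lemmas 3 and 4(b) finish the proof. ∎

**From now on $N$ is as in Proposition 7.** In (3) we then have $H=vH_1+H_0$, with $H_0,H_1$ independent of $v$. The Walker metric is unique up to a factor depending on $u$. Write $\Omega=\frac12dH_1\wedge du=\omega\wedge du$, so that $\omega$ is basic of type $(1,1)$. The symmetries of $R$ and the second Bianchi identity give
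$$R(N,F)=0,\qquad R(N,q)=\pm N\wedge\omega,\qquad(\nabla_NR)(e,q)=\pm N\wedge\nabla_e\omega. \tag{4}$$

The curvature $\bar R$ of $h$ is basic of type $(0,2)$. A leaf is *flat* if $\bar R$ vanishes on it. Then $\mathsf P(F,F)=\mathsf P(N,q)=0$ on that leaf for Walker metrics, and its local quotients by $N$ are Euclidean up to scale.

## 6. Holonomy along the leaves

We treat two situations together.

- **(A)** $X$ is a compact flat $G$-invariant leaf with a nonzero invariant parallel section of $Q^{-a}\otimes\mathcal L^{-b}$, where $a,b>0$. Then $N\cong\mathcal L^\nu$ on $X$, with $\nu=2+b/a$.
- **(B)** $X=M$, $\Omega=0$, Walker metrics have $R(F,F)=0$, and $F$ is defined by a nonsingular closed invariant form $\theta$. Then $N\cong\mathcal L^2$ and we put $\nu=2$. The flat connection on $N$ defines an invariant Weyl connection, whose parallel scales are Walker metrics.

A *frame* at a point now means a scale, a null line $q\not\subset F$, and the value of a Weyl connection preserving $N$. By (F1) and noncompactness of $G$:

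(P) *No compact set of frames meets all of its $G$-translates.*

Fix a smooth *reference frame* field on $X$, using the given connection in (B). A frame field along a curve or surface in a leaf is *parallel* if its connection has $\mathsf P(Y,\cdot)=0$ for all tangent vectors $Y$, and preserves its scale and its line $q$. By (1) and (4), parallel frames exist on the surfaces swept out by $N$-lines over a straight segment.

A *strip* is such a surface with a parallel frame, parametrized by $(t,v)\in[t_0,1]\times[-K,K]$, where $t_0>0$. Here $\partial_v$ is the unit vector of $N\cong\mathcal L^\nu$, and $\partial_t$ is a parallel unit vector orthogonal to $q$.

Relative to the parallel frame, the reference frame is given by three quantities: a scale $r$, a slope $\beta\in\mathbb R^m$ of its hyperplane $q^\perp\cap F$, and the coefficient $\kappa$ of $\Upsilon$. In (B) we take $\kappa=0$. Let $\beta_1$ be the component of $\beta$ along $\partial_t$. Compactness of $X$ gives
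$$|dr|\le Cr\,ds,\qquad|d\kappa|\le Cr^{\nu-2}ds,\qquad|d\beta|\le|\kappa||dt|+Cr^{\nu-1}ds, \tag{5}$$
where $ds=|dt|/r+|dv-\beta_1dt|/r^\nu$ is the reference length.

**Lemma 8.** *For each $\eta>0$ there is $K$ such that no sequence of strips has both of these properties:*

1. *At $(t_0,0)$ we have $\beta=\kappa=0$, and $r\to0$ along the sequence.*
2. *On these strips and all their $G$-images, $r\ge\eta t$ wherever $|\beta|\le K$.*

*Proof.* Consider a strip satisfying the inequality in property 2, with $r,|\beta|,|\kappa|\le1$ at $(t_0,0)$. Follow the curve $dv=\beta_1dt$ up to $t=1$. On it $ds=dt/r$, so (5) bounds $r$. In (A) it then bounds $\kappa$, since $\eta t\le r\le C$ and $\nu>2$ bound $\int r^{\nu-3}dt$. Hence $\beta$ and $v$ are bounded.

Next move along $t=1$ to $v=0$. This has bounded reference length, since $r\ge\eta$. All bounds are independent of $K$, so for large $K$ the conditions $|\beta|,|v|\le K$ persist. Thus the parallel frame at $(1,0)$ lies in a fixed compact set.

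A given $f\in G$ changes the reference frame by a bounded amount. So the argument applies both to a late strip of the sequence and to its $f$-image. This contradicts (P). ∎

**Proposition 9.** *In (A), both $Q$ and $\mathcal L$ have nonzero $G$-invariant parallel sections on $X$. Every polynomial basic tensor on $X$ is parallel.*

*Proof.* Suppose $\mathcal L|_X$ has nontrivial holonomy. Let $\varphi^t$ be the flow of the reference unit field of $N$. Put $\tau(x,t)=r(\varphi^tx)/r(x)$, measured in a parallel scale.

The holonomy of the flow consists of similarities. So there is $\delta>0$ such that, if $\tau(x,\cdot)\ge\lambda$ on $[0,T]$, the holonomy along this segment is defined on the transverse disc of reference radius $\delta\lambda$ at $x$.

*Suppose $\log\tau$ is unbounded.* After reversing time if necessary, some $\tau(x,T)$ with $T>0$ is as large as we wish. Consider the last times in $[0,T]$ at which $\tau$ equals $1,4,4^2,\dots$. Two of the corresponding points are very close. The return map contracts a transverse disc into itself, which gives an attracting closed orbit.

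Each such orbit has a point where $\tau\ge1$ for all positive times, so its basin contains a $\delta$-disc. Hence there are finitely many such orbits, and their union is $G$-invariant.

Each is affinely $\mathbb R_+/\lambda^{\nu\mathbb Z}$ with $\lambda\ne1$, and its Euler field defines a canonical scale. The holonomy on pairs $(q,\kappa)$ is affine, with eigenvalues of moduli $\lambda^{\nu-1}$ and $\lambda^{\nu-2}$. So it has a unique fixed point. We obtain a compact invariant set of frames, contradicting (P).

*Suppose $\log\tau$ is bounded.* Then the $N$-lines are affinely complete and have uniform tubular neighbourhoods. So $Y=\tilde X/N$ is a Hausdorff flat Riemannian manifold.

If $Y$ were complete, a deck transformation of ratio $\ne1$ would fix a point of $Y$, and $\log\tau$ would be unbounded on that orbit. So $Y$ is incomplete. The distance to its metric boundary defines a continuous $G$-invariant scale on $X$, comparable to $r$. It equals $t$ along a shortest segment to the boundary. Strips over this segment contradict Lemma 8.

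Thus $\mathcal L$ and $Q$ have parallel sections, on which $G$ acts by characters $\lambda$ and $\lambda^{2-\nu}$. The volume of $X$ is multiplied by $\lambda^{m+\nu}$, so $\lambda=1$.

Finally, straight lines now lift to $X$ for all time. A tensor is bounded along them, so a polynomial one is parallel. ∎

**Proposition 10.** *In (B), $G$ is inessential.*

*Proof.* The form $d\log r$ is closed on $M$. Suppose its class is a multiple of $[\theta]$. Changing the connection on $\mathcal L$ by that multiple of $\theta$ gives a global metric for which $G$ acts by homotheties. Since the volume is finite, $G$ acts by isometries.

Suppose instead that the classes are independent. We derive a contradiction. The leaves are affine, with charts $(y,v)\in\mathbb R^m\times\mathbb R$ and transitions
$$(y,v)\mapsto(\lambda Oy+y_0,\ \lambda^2v+\beta_0\cdot y+v_0),\qquad O\in\mathrm O(m).$$
Say that a convex set *lifts* if an inverse chart extends over it. At a point $x$ with coordinates $(y_x,v_x)$ and reference frame $(r,\beta)$, put
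$$B(x,c)=\{|y-y_x|\le cr,\ \ |v-v_x-\beta\cdot(y-y_x)|\le cr^2\}.$$
For a uniform $\delta>0$, the box $B(x,\delta)$ lifts, and the reference frames on it are uniformly comparable.

By independence, there are loops with bounded $\theta$-period and arbitrarily negative period of $d\log r$. Push such a loop into a leaf along a flow with $\theta=1$. This shows that every point starts a leafwise path of bounded length along which $r$ halves. Concatenating these paths and using (5), we get a path with $r\to0$ that stays in $B(x,C_0)$, for a uniform $C_0\geq1$. Hence
$$B(x,C_0)\text{ never lifts.} \tag{6}$$

Let $(C_k)$ be the statement that some lifted cylinder $\{|y|<1,\ |v|<k\}$ contains a point with $v=0$, $\beta=0$ and $r\le1/k$. For large $k$, (6) gives $r\ge(1-|y|)/C_0$ on any lifted cylinder of this size, wherever $|v|,|\beta|\le K$. Applying Lemma 8 to radial strips shows that **$(C_k)$ fails for some $k$.** Fix this $k$.

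If all $N$-lines were complete, every point would lie on the axis of a lifted infinite cylinder of radius $\delta r$. A maximal such cylinder has finite radius by (6). On it $\inf r=0$, since otherwise it could be enlarged. After a change of chart this gives $(C_k)$. So some $N$-line is incomplete, say in the positive direction.

On a small transverse disc centred on that line, the remaining affine length $l(y)$ is lower semicontinuous. For large $\Lambda$, the function $l(y)+\Lambda|y|^2$ has an interior minimum. After a change of chart we obtain a lifted region
$$D=\{-\varepsilon<v<-\Lambda|y|^2\}$$
whose axis does not extend to the tip. Let $(r,\beta)$ be the reference frame at $x_s=(0,-s)$, and let $s\to0$. We make four estimates.

1. The box $B(x_s,\delta)$ misses the tip. So $\delta r^2\le s$.
2. We have $|\beta|r\to0$. Otherwise these boxes contain points converging to an interior point of the axis. The lifts of a box and of $D$ agree on their convex intersection, so $r$ would vanish at that point.
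3. We have $|\beta|\le C(\Lambda)r$ for small $s$. Put $y=r\hat y$ and $v+s-\beta\cdot y=r^2\hat v$. On any fixed bounded set and for small $s$, $D$ contains the region
$$\hat v+(\beta/r)\cdot\hat y+\Lambda|\hat y|^2<0 .$$
If $|\beta|/r$ is large, this contains any prescribed bounded part of $\{\hat y\cdot\beta/|\beta|<-\delta/4\}$. A large cylinder there, containing the point $\hat y=-\delta\beta/(2|\beta|)$, $\hat v=0$ of $B(x_s,\delta)$, would give $(C_k)$.
4. By (6), $B(x_s,C_0)\not\subset D$. With estimate 3 this gives $s\le C(\Lambda)r^2$.

So for small $s$, the frame at $x_s$ with scale $\sqrt s$ and slope $0$ lies in a compact set depending only on $\Lambda$. The same holds for $fD$, for each $f\in G$. This contradicts (P). ∎

## 7. Compact leaves and null rotations

Let $\mathcal P_1=\mathrm O(m)\ltimes\mathbb R^{m+1}$ be the structure group left after fixing a scale, a vector in $N$, and the class of Weyl connections preserving $N$. A noncompact algebraic subgroup of $\mathcal P_1$ meets $\mathbb R^{m+1}$ nontrivially. So, by (F4), Lemma 1 for $\mathcal P_1$ produces fields in $\mathfrak h_x$ whose linear part is a null rotation about $N$.

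**Proposition 11.** *Let $L$ be a leaf as in (A). Suppose there is a $G$-invariant analytic germ along $L$ of a density $\rho$ of weight $-w<0$, with $\rho^L$ nowhere zero. Then $L$ has arbitrarily small invariant neighbourhoods that carry an invariant metric and an invariant smooth cutoff function equal to 1 near $L$.*

*Proof.* By Proposition 9, $G$ preserves a volume and a $\mathcal P_1$-reduction on $L$. Lemma 1 gives a field with null rotation isotropy at a point of $L$. It induces a similarity field with zero 1-jet on the local quotient $L/N$. So it is tangent to $N$ along $\tilde L$.

For $Y\in\mathfrak k$, write $\nabla_NY=\sigma_YN$. Since $Y$ preserves the connection on $N$, we have $d\sigma_Y=\pm\iota_Y\Omega$. So $\sigma_Y$ is basic. Let $\mathfrak a$ be the space of fields that are tangent to $N$ along $\tilde L$ and have $\sigma_Y=0$ there. We have just seen that $\mathfrak a\neq0$.

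On $\tilde L$, an element of $\mathfrak a$ equals $c\,\partial_v$, and by (F4) it is determined by $c$. Since it preserves the class of Walker metrics, the Hessian of $c$ is a constant multiple of $h$. So $c$ is a polynomial of degree at most two in Euclidean coordinates.

The group of all lifts of $G$, including the deck transformations, acts on these polynomials through Euclidean isometries. Thus $\mathfrak a$ has an invariant filtration with orthogonal actions on the graded pieces. So does every quotient of $\mathfrak a$ or of $S^2\mathfrak a$.

If some $\sigma_Y$ with $Y\in\mathfrak a$ is not identically zero, consider the span of these functions. Otherwise consider the span of the densities $g(Y,Y')$, for $Y,Y'\in\mathfrak a$. These are then basic, and they are not all zero by (F4). In either case, sum the squares of an orthonormal basis of the lowest nonzero filtration piece. This gives an invariant basic germ $\phi\not\equiv0$ along $L$, of weight $w'\in\{0,4\}$, vanishing on $L$.

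We now construct an invariant function $\psi\geq0$ that is locally $u^{j}$ times a unit, with $j>0$.

- If $\phi^L$ is parallel, take $\psi=\phi^{2w}\rho^{2w'}$.
- Otherwise $\phi^L$ is not polynomial, by Proposition 9. The construction of Lemma 5(i) gives an invariant scale near $L$. Take $\psi=\sum_{i\le J}|\nabla^i\phi|^2$, measured in that scale.

Dividing $|\rho|$ by a suitable power of $\psi$ gives a positive analytic invariant density, hence a metric. Small sublevel sets of $\psi$ are connected and relatively compact in a tubular neighbourhood of $L$. By analytic continuation from $L$, each $f\in G$ preserves these sets, together with $\psi$ and the metric on them. Functions of $\psi$ give the cutoffs. ∎

**Lemma 12.** *Suppose there is a natural parallel scalar $\pi\not\equiv0$ of type $(a,b)$ with $a,b>0$. If $\mathfrak h_x$ contains a null rotation about $N$ on a set of positive measure, then $\Omega=0$.*

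*Proof.* Near a generic point, choose such fields $Y_x$ depending analytically on $x$. Choose the Walker metric so that $\pi=1$ in (3).

For $Y\in\mathfrak k$, write $Y(u)=\xi(u)$ and $L_Yg=2\psi(u)g$. With $\varpi=\frac12H_1du$ the connection form of $N$, we have
$$a\xi'+b\psi=0,\qquad L_Y\varpi=d(\xi'-2\psi).$$
For $Y=Y_x$, the quantities $\xi$, $\xi'$ and $L_Y\varpi$ vanish at $x$. Hence $\xi''$ does too.

A finite-dimensional Lie algebra of analytic fields on a line has dimension at most three. So at a generic point its elements are determined by their 2-jets. Therefore $Y_x$ lies in the subalgebra $\mathfrak k^0=\{\xi=0\}$. Its elements are Killing and satisfy $\iota_Y\Omega=0$.

Let $Z\in\mathfrak k^0$ be the derivative of $x\mapsto Y_x$ in the direction $q$, and let $A=\nabla Y_x(x)$. Then $Z(x)=-Aq$ and $\nabla Z(x)\in N\wedge E$. So $V=[Y_x,Z]$ satisfies $0\neq V(x)\in N$ and $\nabla V(x)=0$.

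Differentiate $\iota_V\Omega=0$ twice along the geodesic with velocity $q$. Since $V$ is a Jacobi field, $\Omega(R(q,N)q,q)=0$. By (4), this says $|\omega|^2=0$. ∎

## 8. Proof of the Theorem

By Propositions 6 and 7 we may assume that $N$ is as in §5. In this section, "tensor" means a natural basic tensor of type $(a,b)$ with $a,b\ge0$. Whenever a finite invariant set of leaves occurs, we pass to the subgroup preserving each of them.

### Case I: some nonzero tensor $S$ is non-polynomial, or has type $(0,b)$ with $b>0$

The common zero set of all the densities from Lemma 5 lies in finitely many compact leaves. Let $L$ be a leaf meeting it. Then $L$ is flat, by Lemma 5(ii) for $\bar R$. Every nonzero tensor $T$ has polynomial $T^L$, so some derivative $T^*=\nabla^dT$ has the same order along $L$ and a parallel leading coefficient.

Put $\rho=|S^*|^2$ if $S$ has type $(0,b)$ with $b>0$. Otherwise put
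$$\rho=|(\nabla S^*)^*|^2/|S^*|^2 .$$
This is an analytic invariant density of negative weight near $L$. It vanishes on $L$, and $\rho^L$ is parallel. So $L$ satisfies (A), and Proposition 11 gives an admissible density positive on $L$. Lemma 2 finishes this case.

**In the remaining cases $\bar R=0$ and all tensors are polynomial.**

### Case II: some tensor is not parallel

After differentiating, we have a tensor $T$ with $\nabla^2T=0$ and $\nabla T\not\equiv0$. Then $\pi=|\nabla T|^2$ is parallel of type $(a,b)$ with $b>0$. Also $a>0$, since we are not in Case I.

*The linear map $e\mapsto\nabla_eT$ has constant rank.* Otherwise its rank drops on a compact leaf $L$, which satisfies (A) because of $\pi^L$. By Proposition 9, $T^L$ is parallel. So Proposition 11 applies with $\rho=\pi/|T|^2$.

On the resulting neighbourhood minus $L$, the metric and $\pi$ give a finite invariant measure and a $\mathcal P_1$-reduction. Lemmas 1 and 12 give $\Omega=0$. By Proposition 9, $N$ then has a parallel section near $L$. This identifies $Q$ with $\mathcal L^2$, and turns a root of $\pi$ into a holonomy-invariant transverse measure with continuous density, positive off $L$.

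So $L$ has trivial holonomy, and the nearby leaves are compact. They carry parallel sections of $Q$ and $\mathcal L$. On them $T$ is bounded and affine, hence parallel. This contradicts $\nabla T\not\equiv0$.

*An invariant flow.* Let $\bar Z\in E$ be obtained by applying the pseudo-inverse of $\nabla T$ to $T$. It is analytic, and $\nabla\bar Z$ is the orthogonal projection onto $(\ker\nabla T)^\perp$. Put $z=|\bar Z|$, a density of weight 1. If $z$ has no zero, it is an invariant scale and we are done.

Suppose $\Sigma=\{z=0\}$ is nonempty. There is a unique Weyl connection preserving $N$ and $\pi$. Use it to define the natural vector field $Z=\frac12\operatorname{grad}z^2$, which is tangent to $F$ and projects to $\bar Z$.

The field $Z$ vanishes on the compact submanifold $\Sigma$, and its linearization is the identity on the normal bundle. So $\Sigma$ is a repeller. The set $\mathcal A$ of points whose backward orbit does not converge to $\Sigma$ is nonempty, compact, disjoint from $\Sigma$, and invariant under $G$ and the flow.

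The flow preserves $N$ and $F$, and multiplies $z$ by $e^t$ in a parallel scale. Measure lengths over $\mathcal A$ using $z$ and $\pi$. Then the forward flow does not expand $E$, and it expands $Q$ by $e^{bt/a}$. Hence $E$ has a unique continuous invariant complement in $TM/N$ over $\mathcal A$. It consists of the vectors that decay exponentially in backward time.

This complement is $G$-invariant and determines a null line $q$. Together with $z$, $\pi$ and the Weyl connection, it gives a compact $G$-invariant subset of $\hat M$. This contradicts (F1). So $\Sigma$ is empty.

### Case III: all tensors are parallel

By (4), $C(e)=R(e,q)|_E$ defines a tensor $C:E\to\mathfrak{so}(E)$. We first show $C=0$; compare the case $\alpha=-2$ in [AG].

Changing the Weyl connection changes $\nabla_qC$ by a multiple of $C$. So $C\otimes\nabla_qC-\nabla_qC\otimes C$ is a tensor, and is parallel. By the Ricci identity, $C(e)\cdot C$ is proportional to $C$. It is also orthogonal to $C$, so it vanishes:
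$$[C(x),C(y)]=C(C(x)y).$$
Thus $E_0=\ker C$ and $E_0^\perp$ are preserved by every $C(x)$, and $C(x)y=-C(y)x$ on $E_0^\perp$. The first Bianchi identity says that the cyclic sum of $\langle C(x)y,y'\rangle$ is zero. It forces this form to vanish on $E_0^\perp$, where it is alternating, and also for $y,y'\in E_0$. So $C=0$, and $R(F,F)=0$.

**Suppose $n\ge4$.** We claim that $\omega=0$. Where $\omega\ne0$, shifting $q$ by $\beta\in E$ changes $W(q,\cdot,q,\cdot)$ by the trace-free part of $\pm(\beta\otimes\omega+\omega\otimes\beta)$. This is injective in $\beta$. Minimizing the norm of $W(q,\cdot,q,\cdot)$ therefore selects a natural line $q$. By (4) it is parallel along $N$.

The Weyl connection preserving $N$ and $|\omega|$ has $\Upsilon=\kappa\,du$, with $d\kappa|_F=\omega/3$. For this connection, the leafwise derivative of $q$ is natural and basic. After multiplication by a power of $|\omega|^2$ it is analytic on $M$, so it is parallel. But by (1), the skew part of its derivative is
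$$R(e,e')q=d\kappa(e)e'-d\kappa(e')e ,$$
which is nonzero since $m\geq2$. So $\omega=0$.

Now $W$ reduces to a nonzero parallel tensor $S$ of type $(2,0)$; the Walker metrics are plane waves. The density $|S|^{1/2}$ is an invariant transverse measure of full support, so the foliation has no holonomy.

If $S$ has no zero, put $\theta=|S|^{1/2}$. Otherwise $S$ vanishes on finitely many compact leaves. Then the foliation is a fibration over a circle. A finite-index subgroup of $G$ fixes a point of that circle and preserves the measure, so it acts trivially there. In this case let $\theta$ be the pullback of a volume form of the circle.

In both cases we are in situation (B), and Proposition 10 applies.

**Suppose $n=3$.** Since $\omega$ is parallel, the Cotton tensor reduces to a tensor $S\not\equiv0$ of type $(2,1)$, which is parallel.

If $\omega\equiv0$, take the Weyl connection preserving $N$ and $|S|$. Its component $\mathsf P(q,q)$ is natural and basic, with leafwise derivative $\pm S$. Multiplying by a power of $|S|^2$ gives a non-parallel tensor. So $\omega\not\equiv0$.

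Then $\sigma=|S|/|\omega|^2$ is an invariant scale away from finitely many compact leaves $L$. Each of these satisfies (A), because of $|\omega^L|^2$.

- If $\sigma^{-2}$ is analytic near $L$, Proposition 11 applies.
- Otherwise $\sigma$ vanishes on $L$, and $\sigma|\omega|$ is an invariant transverse measure with continuous density near $L$. The measure of a transversal from $L$ is then an invariant function, locally of the form $|u|^j$ times a unit. Dividing $\sigma$ by a suitable power of it gives an invariant scale near $L$, and functions of it give invariant cutoffs.

Gluing these local scales to $\sigma$ with the invariant cutoffs gives a smooth invariant metric on $M$. This completes the proof of the Theorem. ∎

## References

[AG] D. Alekseevsky, A. Galaev, *Conformally homogeneous Lorentzian spaces*, arXiv:2407.03095.

[Am] A. Amores, *Vector fields of a finite type G-structure*, J. Differential Geom. 14 (1979).

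[Bi] D. Birkes, *Orbits of linear algebraic groups*, Ann. of Math. 93 (1971).

[Ca] Y. Carrière, *Autour de la conjecture de L. Markus sur les variétés affines*, Invent. Math. 95 (1989).

[DFMPZ] S. Dumitrescu, C. Frances, K. Melnick, V. Pecastaing, A. Zeghib, *A local Lorentzian Ferrand–Obata theorem for conformal vector fields*, arXiv:2511.03713.

[DG] G. D'Ambra, M. Gromov, *Lectures on transformation groups: geometry and dynamics*, Surveys in Differential Geometry 1 (1991).

[DO] A. Di Scala, C. Olmos, *The geometry of homogeneous submanifolds of hyperbolic space*, Math. Z. 237 (2001).

[FM1] C. Frances, K. Melnick, *Formes normales pour les champs conformes pseudo-riemanniens*, arXiv:1008.3781.

[FM2] C. Frances, K. Melnick, *The Lorentzian Lichnerowicz conjecture for real-analytic, three-dimensional manifolds*, arXiv:2108.07215.

[Fr] C. Frances, *About pseudo-Riemannian Lichnerowicz conjecture*, arXiv:1211.0635.

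[Fri] D. Fried, *Closed similarity manifolds*, Comment. Math. Helv. 55 (1980).

[He] S. Hervik, *A spacetime not characterized by its invariants is of aligned type II*, Class. Quantum Grav. 28 (2011).

[Ko] S. Kobayashi, *Transformation Groups in Differential Geometry*, Springer, 1972.

[LMZ] T. Leistner, L. Mehidi, A. Zeghib, *Locally conformally homogeneous Lorentzian spaces*, arXiv:2602.02723.

[Meh] L. Mehidi, *Conformal quotients of plane waves, and Lichnerowicz conjecture in a locally homogeneous setting*, arXiv:2503.08614.

[Mel] K. Melnick, *A Frobenius theorem for Cartan geometries, with applications*, Enseign. Math. 57 (2011).

[MP] K. Melnick, V. Pecastaing, *The conformal group of a compact simply connected Lorentzian manifold*, arXiv:1911.06251.

[Pe] V. Pecastaing, *Lorentzian manifolds with a conformal action of SL(2,R)*, Comment. Math. Helv. 93 (2018).

[Wa] A. G. Walker, *Canonical form for a Riemannian space with a parallel field of null planes*, Quart. J. Math. 1 (1950).

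[Ze] A. Zeghib, *Isometry groups and geodesic foliations of Lorentz manifolds I*, Geom. Funct. Anal. 9 (1999).
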